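# Distance-regular graphs with bounded smallest eigenvalue

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify the distance-regular graphs of diameter $D\ge3$ whose valency is large compared with the absolute value of the smallest eigenvalue. They are the Hamming, Johnson, Grassmann and bilinear forms graphs, the flag graphs of generalized polygons, and possibly one explicit family with smallest eigenvalue $-5$. This proves the 2010 conjecture of Koolen and Bang, and also treats the case $c_2=1$, which the conjecture leaves out. For fixed $D$, the valency of every other graph is bounded by a polynomial in the absolute value of its smallest eigenvalue.

## 1. Introduction

The central question about distance-regular graphs is which ones exist besides the classical families. Brouwer and Pasechnik [4] constructed two new families, one of which has diameter 3, valency $q^3-1$ and smallest eigenvalue $-q^2-1$. New families of unbounded diameter were found by van Dam and Koolen [6] and, very recently, by Qiao, Xia, Ge and Koolen [17]. In all these families the smallest eigenvalue tends to $-\infty$ with the valency. We show that, with one possible exception, every further family of diameter at least 3 must behave in this way.

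A distance-regular graph of valency $k$ and smallest eigenvalue $-m$ is *geometric* if its edges can be partitioned into cliques of size $1+k/m$.

**Previous results.** Sims and Neumaier [16] settled diameter 2. For each $m$, all but finitely many connected non-complete strongly regular graphs with smallest eigenvalue $-m$ are complete multipartite, Latin square or Steiner graphs. For $D\ge3$ and $c_2\ge2$, Koolen and Bang [10] proved that all but finitely many distance-regular graphs with smallest eigenvalue at least $-m$ are geometric. They proposed the following.

> **Conjecture** [10, Conjecture 7.4]. A geometric distance-regular graph with smallest eigenvalue $-m$, $D\ge3$ and $c_2\ge2$ is a Johnson, Grassmann, Hamming or bilinear forms graph, or its number of vertices is bounded by a function of $m$.

The case $m=3$ is due to Bang, Bang–Koolen and Gavrilyuk–Makhnev (see [12, §4]). Graphs with classical parameters were handled by Metsch [15], with improvements by Lv and Koolen [13].

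The best general result I know is that of Lv and Koolen [14]. In the notation of Section 2, they settle the case $\phi_1=\tau_2\ge2$. For $2\le\phi_1<\tau_2$ they obtain either the local structure or a bound on $k$ involving $\phi_2$, which is not known to be bounded. They leave the case $\phi_1=1$ open.

Much less was known for $c_2=1$. For example, [1, Remark 10.3] records as open whether there are infinitely many such graphs of order $(s,2)$, that is, locally the disjoint union of three $s$-cliques.

**New results.**

**Theorem 1.** *There are an absolute constant $C$ and a function $f$ with the following property. Let $\Gamma$ be a distance-regular graph with diameter $D\ge3$, valency $k$ and smallest eigenvalue at least $-m$, where $m\ge2$ is an integer. Then one of the following holds.*

* **(a)** *$\Gamma$ is a Hamming, Johnson, Grassmann or bilinear forms graph.*
* **(b)** *$\Gamma$ is the point graph of a generalized $2D$-gon of order $(s,1)$, with $D\in\{3,4,6\}$.*
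* **(c)** *$\Gamma$ has smallest eigenvalue $-5$ and intersection array $\{5s,4s,4s-16;\,1,1,25\}$, with $s+1$ a square. It is the intersection graph of the 5-cliques of a strongly regular graph with $\lambda=3$ and $\mu=1$.*
* **(d)** *$k\le m^{CD}$ and $k\le f(m)$.*

*For geometric graphs one can take $f(m)=m^{Cm}$.*

I know of no graph of type (c), but I cannot exclude them. They have $c_2=1$, so they do not affect the conjecture.

**Corollary 2.**

1. *The Koolen–Bang conjecture is true.*
2. *For each $m$, only finitely many distance-regular graphs with $k\ge3$, $D\ge3$ and smallest eigenvalue at least $-m$ lie outside (a)–(c).*
3. *The diameter of a distance-regular graph with $k\ge3$ is bounded in terms of its smallest eigenvalue.*
4. *There are only finitely many distance-regular graphs of order $(s,2)$ with $c_2=1$.*

Part 3 supplies the bound on the head to which [11] reduces its Conjecture 5.8.

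The proof has two halves. Section 3 constructs convex subgeometries when $c_2\ge2$ and $\phi_2$ is small, and a count then forces classical parameters. Section 4 shows that in all other cases the eigenvalues other than $k$ and $-m$ cluster around the clique size. Section 5 treats that situation arithmetically.

## 2. Preliminaries

We use the standard notation of [3]: $a_i,b_i,c_i,k_i$, the number $n$ of vertices, and the adjacency matrix $A$. Write $\partial$ for distance and $B_i(x)$ for the ball of radius $i$ about $x$.

For an eigenvalue $\theta$ with standard sequence $(u_i)$, there are unit vectors $\hat x$ in its eigenspace with $\langle\hat x,\hat y\rangle=u_{\partial(x,y)}$. Its multiplicity is $\operatorname{mult}(\theta)=n/\sum k_iu_i^2$. All implied constants in $O(\cdot)$ are absolute.

### Results used without proof

**(R1)** [10, Lemma 3.2, Theorems 1.3 and 5.3, proof of Theorem 3.3]. Let $\Gamma$ be non-geometric, with $D\ge3$ and smallest eigenvalue at least $-m$. Then
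$$a_1\le m^2c_2,\qquad k<m(a_1+m),\qquad k<D^2(2m^4)^{2D+4}.$$
For each $m$, only finitely many such graphs have $c_2\ge2$.

**(R2)** [10, Lemma 4.2 and Theorem 3.5]. A geometric graph with $c_2\ge2$ contains an induced quadrangle, so Terwilliger's bound $D\le2k/(a_1+2)$ applies. If its smallest eigenvalue is $-m$, then $a_1+2\ge 1+k/m$, and hence $D<2m$.

**(R3)** [15, Corollary 1.3] and [3, Theorem 6.1.1], in the explicit form of [13, Theorem 1]. Put $[i]=1+q+\dots+q^{i-1}$. Suppose that $D\ge3$ and
$$c_i=[i](1+a[i-1]),\qquad b_i=([D]-[i])(\beta-a[i]),$$
with integers $q\ge1$ and $0\le a\le q$. If $\beta\ge5q^3[D]$, then $\Gamma$ is as in (a).

**(R4)** [3, Theorem 4.2.16]. A distance-regular line graph with $D\ge3$ is a polygon, the line graph of a Moore graph of valency 3, 7 or 57, or as in (b).

**(R5)** [7, 8, 9]; see [3, §6.8]. A Moore geometry of diameter $d$ is a finite regular partial linear space of diameter $d$ in which any two points are joined by a unique path using at most $d$ lines. If lines have at least three points and points are on at least three lines, then $d\le2$.

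**(R6)** [1]. For each $k\ge3$ there are only finitely many distance-regular graphs of valency $k$. This is used only for parts 2–4 of Corollary 2.

### Geometric graphs

Until Section 6, $\Gamma$ is geometric with smallest eigenvalue $-m$ and $D\ge3$. We call vertices *points* and the cliques of the partition *lines*. Each line has $t=1+k/m$ points, and each point is on $m$ lines. The following facts are standard ([10, §4], [13, §2.2]).

If $\partial(x,L)=i$ for a line $L$, then $i\le D-1$. Exactly $\phi_i$ points of $L$ are at distance $i$ from $x$, where $1\le\phi_i<t$. We call these points *near*. The other points of $L$ are at distance $i+1$ and are called *far*. The standard sequence of $-m$ satisfies
$$\phi_iu_i+(t-\phi_i)u_{i+1}=0.\tag{1}$$

If $\partial(x,y)=i$, let $S(x,y)$ be the set of lines through $x$ at distance $i-1$ from $y$. These are exactly the lines through $x$ contained in $B_i(y)$. Their number $\tau_i$ depends only on $i$. If $z$ lies on a geodesic from $x$ to $y$, then $S(x,z)\subseteq S(x,y)$. We have
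$$0=\tau_0<1=\tau_1\le\dots\le\tau_{D-1}<\tau_D=m,\qquad c_i=\tau_i\phi_{i-1},\qquad b_i=(m-\tau_i)(t-\phi_i).$$

Let $r$ be the largest index with $\tau_r=1$. Put $\alpha=\phi_r$ and $\tau=\tau_{r+1}\ge2$.

**Lemma 3.** *Let $\partial(x,L)=j$ with $1\le j\le r$. Distinct near points $y\in L$ give distinct one-element sets $S(x,y)$, and $\phi_j\le\tau_{j+1}$. In particular, $\phi_j=1$ for $j<r$ and $\alpha\le\tau$. Moreover, $c_2\ge2$ if and only if $r=1$.*

*Proof.* The sets $S(x,y)$ all lie in $S(x,y')$ for a far point $y'\in L$. So the first claim implies the rest.

We use induction on $j$, the case $j=1$ being clear. Let $j\ge2$, so that $\phi_{j-1}=1$. Suppose $S(x,y_1)=S(x,y_2)=\{\ell\}$ for near points $y_1\ne y_2$. Choose $x_i\in\ell$ with $\partial(x_i,y_i)=j-1$. Both $x_i$ are at distance $j-1$ from $L$, so $\partial(x_1,y_2)=j$. Then $S(y_2,x_1)$ contains $L$. It also contains the nonempty set $S(y_2,x_2)$, which does not contain $L$. This contradicts $\tau_j=1$. ∎

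### Standing assumption

Fix a large absolute constant $C_1$, and then an absolute constant $C_2$ that is large in terms of $C_1$. Put $\eta=m^{-C_1}$. In Sections 3–5 we assume that $m\ge3$ and
$$t\ge m^{C_2D}\ \text{ if } r=1,\qquad t\ge m^{C_2}\ \text{ if } r\ge2.\tag{2}$$

## 3. The classical case

**Proposition 4.** *If $r=1$ and $\phi_2\le t/(2m^2)$, then $\Gamma$ is as in (a).*

We assume these hypotheses throughout this section. Put $q=\tau_2-1\ge1$, so that $\phi_1\le q+1\le m$. Let $e$ be the least index with $\phi_e>t/(2m^2)$, and put $e=D$ if there is none. Then $3\le e\le D$.

### 3.1 Close lines

Two lines are *$i$-close* if every point of one is within distance $i$ of every point of the other. A line with more than $\phi_i$ points in a ball of radius $i$ lies in that ball. Hence, for $i<D$:

$(*)$ If $\ell$ and $L$ are not $i$-close, then at most $\phi_i$ points $y\in L$ satisfy $\ell\subseteq B_i(y)$.

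For $i=2$, the next lemma is the "ELS property" used by Lv and Koolen [13, 14].

**Lemma 5.** *Let $1\le i<e$ and $\partial(x,L)=i-1$. For every far point $y\in L$, the set $S(x,y)$ consists of the lines through $x$ that are $i$-close to $L$.*

*Proof.* These lines belong to $S(x,y)$ for every far $y$. By $(*)$, each other line through $x$ belongs to $S(x,y)$ for at most $\phi_i$ far points $y$. Since $t>m\phi_i+\phi_{i-1}$, the claim holds for some far $y$. Since $|S(x,y)|=\tau_i$, it then holds for all of them. ∎

### 3.2 Flats, spaces and quads

The constructions below are modelled on the quads and convex subspaces of near polygons [18, 5].

An *$i$-flat* at $z$ is a set $F=S(z,w)$ with $\partial(z,w)=i$. Define
$$H_i(z,F)=\{y:\ \partial(z,y)\le i,\ S(z,y)\subseteq F\}.$$
An *$i$-space* is a nonempty set $H$ such that for every $z\in H$ there is an $i$-flat $H_z$ at $z$ with $H=H_i(z,H_z)$.

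In an $i$-space, $H_z$ is the set of lines through $z$ that contain a second point of $H$, and these lines lie in $H$. Also, $H$ is convex and has diameter $i$. Therefore, for $j\le i$, the number of points of $H$ at distance $j$ from a given point of $H$ is
$$k_j^H=\prod_{l<j}\frac{(\tau_i-\tau_l)(t-\phi_l)}{c_{l+1}}.\tag{3}$$

To prove that all sets $H_i(z,F)$ are $i$-spaces, it suffices to prove the following.

$(\mathrm M_i)$ If $F$ is an $i$-flat at $z$ and $z'$ lies on a line of $F$, then $H_i(z,F)=H_i(z',F')$ for some $i$-flat $F'$ at $z'$.

Indeed, we can then move the base point along a geodesic to any $y\in H_i(z,F)$. Each step uses a line of $S(\cdot,y)$, which lies in the current flat.

We call 2-spaces *quads*.

**Lemma 6.** *Two distinct concurrent lines $L,M$ lie in a unique quad $Q(L,M)$. Every point of a quad is within distance 1 of every line of that quad.*

*Proof.* In this proof "close" means 2-close. Fix $L$. A *transversal* is a line meeting $L$ in exactly one point, its *foot*. Two transversals are *related* if they are close and have distinct feet. By Lemma 5, a transversal is related to exactly $q$ transversals at each other foot.

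*Step 1: if $M,M',M''$ have distinct feet $z,x',x''$ and $M$ is related to $M'$ and $M''$, then $M'$ is related to $M''$.*

At least $t-2\phi_1$ points $y\in M$ are at distance 2 from both $x'$ and $x''$. Each such $y$ has $\phi_1$ neighbours on $M'$. At least one of them, $w$, lies outside $M$: if $M$ and $M'$ meet, then $x'$ has two neighbours on $M$, so $\phi_1\ge2$.

The line $yw$ lies in $S(y,x')$. This set equals $S(y,x'')$, by Lemma 5 applied to $y$ and $L$. By Lemma 5 applied to $y$ and $M''$, the line $yw$ is close to $M''$. So $M''\subseteq B_2(w)$.

Each $w$ arises from at most $\phi_1$ points $y$. We thus obtain at least $t/m-2>\phi_2$ such points $w\in M'$, and Step 1 follows from $(*)$.

Consequently each connected component $\mathcal C$ of the relation has exactly $q$ transversals at each foot, and any two of them with distinct feet are related. For $z\in L$, let $F_z$ consist of $L$ and the members of $\mathcal C$ with foot $z$. Let $Q$ be the union of $L$ and the members of $\mathcal C$.

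*Step 2: $F_z$ is a 2-flat, and $Q=H_2(z,F_z)$.*

Let $M\in\mathcal C$ have a foot other than $z$, and let $w\in M\setminus L$. If $\partial(z,w)=2$, then $S(z,w)=F_z$ by Lemma 5. If $w$ is adjacent to $z$, then $zw$ meets $M$, so it is close to $M$ and belongs to $F_z$. Hence $F_z$ is a flat and $Q\subseteq H_2(z,F_z)$.

Conversely, points on the lines of $F_z$ lie in $Q$. Suppose that $\partial(z,w)=2$ and $L\in S(z,w)$. Then $w$ lies on a transversal $M$ with a foot other than $z$, and $S(z,w)$ is the flat at $z$ belonging to the component of $M$. If this flat is $F_z$, then $M\in\mathcal C$ and $w\in Q$. This proves Step 2.

The last paragraph also shows that every 2-flat containing $L$ comes from a component. So $(\mathrm M_2)$ holds, and the quads containing $L$ correspond to the components. Both claims follow. ∎

Thus, at each point of $L$, the quads containing $L$ partition the other $m-1$ lines into sets of size $q$. By (3), a quad has at least $t^2/(2m)$ points.

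**Lemma 7.** *Let $1\le i<e$ and $\partial(a,L)=i-1$. Let $\mathcal Q$ be the set of quads that contain $L$ and lie in $B_i(a)$. For every far point $y\in L$, the set $S(y,a)$ consists of $L$ and the lines through $y$ in members of $\mathcal Q$.*

*Proof.* These $1+q|\mathcal Q|$ lines belong to $S(y,a)$. So it suffices to prove equality for one far $y$.

Let $Q\notin\mathcal Q$ be a quad containing $L$, and choose $p\in Q\setminus B_i(a)$. The point $p$ has at most $(q+1)\phi_i$ neighbours in $Q\cap B_i(a)$. By Lemma 6, every line contained in $Q\cap B_i(a)$ passes through one of them. So there are at most $q(q+1)\phi_i$ such lines.

Summing over all such $Q$ gives at most $m(m-1)\phi_i<t-\phi_{i-1}$ lines. Hence some far $y\in L$ lies on none of these lines other than $L$. Equality holds for this $y$. ∎

In particular, for $i<e$, an $i$-flat at $y$ that contains two lines of a quad contains all lines of that quad through $y$.

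**Lemma 8.** *Let $\partial(w,L)=j<e$. Let $z\in L$ be near and $z'\in L$ be far. The quads $Q(L,M)$ with $M\in S(z,w)$ are distinct, and all their lines through $z'$ lie in $S(z',w)$. Hence $\tau_{j+1}\ge1+q\tau_j$.*

*Proof.* The quads are distinct by the preceding remark, since $L\notin S(z,w)$. Each $M$ lies in $B_j(w)$, so $Q(L,M)\subseteq B_{j+1}(w)$ by Lemma 6. ∎

**Lemma 9.** *Let $2\le i<e$, and suppose that $\tau_j=[j]$ for all $j\le i$. Then every set $H_i(z,F)$ is an $i$-space.*

*Proof.* We verify $(\mathrm M_i)$. Let $F=S(z,a)$ and $L\in F$, and put $\mathcal Q=\{Q(L,M):M\in F\setminus\{L\}\}$. For $y\in L$, let $F_y$ be the set of lines through $y$ in members of $\mathcal Q$. Then $F_z=F$ by Lemma 7.

We first show that $F_y$ is an $i$-flat. If $\partial(a,y)=i$, this is Lemma 7. Otherwise $\partial(a,y)=i-1$, and we choose $\ell\in S(a,z)\setminus S(a,y)$. The line $\ell$ is at distance $i-1$ from both $z$ and $y$. As $t>2\phi_{i-1}$, it has a point $a'$ at distance $i$ from both. Lemma 5 gives $S(z,a')=F$, so we may replace $a$ by $a'$.

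Now let $w\in H_i(y_0,F_{y_0})$ for some $y_0\in L$. Then $j=\partial(w,L)\le i-1$, because $\partial(y_0,w)=i$ forces $L\in F_{y_0}=S(y_0,w)$. Let $y,y'\in L$ be near and far with respect to $w$. Since $\tau_{j+1}=1+q\tau_j$, the line $L$ and the lines given by Lemma 8 make up all of $S(y',w)$. Therefore
$$S(y,w)\subseteq F_y\iff Q(L,M)\in\mathcal Q\text{ for all }M\in S(y,w)\iff S(y',w)\subseteq F_{y'}.$$
Both near and far points exist, so the inclusion at $y_0$ implies the inclusion at every point of $L$. Thus $H_i(y,F_y)$ does not depend on $y\in L$. ∎

### 3.3 The parameters are classical

**Lemma 10.** *We have $e=D$, and $\tau_i=[i]$ for all $i\le D$.*

*Proof.* Let $2\le i<e$, and suppose that $\tau_j=[j]$ for $j\le i$. This holds for $i=2$. Put $m^*=\tau_{i+1}$ if $i+1<e$, and $m^*=m$ if $i+1=e$. We claim that $m^*\le1+q\tau_i$.

Suppose not. Take an $i$-space $H$ and a point $x\in H$. By (3), $k_i^H\ge k_i/m^i$. We shall find a set $\Omega$ such that, for at least $k_i^H/2$ points $z\in H$, some line $L\notin H_z$ through $z$ lies in $(m^*-1)/q$ quads contained in $\Omega$.

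If $i+1=e$, take $\Omega$ to be the set of all points.

If $i+1<e$, choose a line $L_0\notin H_x$ through $x$. It is at distance $i$ from every $z\in H$ with $\partial(x,z)=i$. By averaging, some $a\in L_0$ is at distance $i+1$ from at least half of these points $z$. Take $\Omega=B_{i+1}(a)$ and $L\in S(z,a)\setminus H_z$, and apply Lemma 7.

Since $(m^*-1)/q>\tau_i=|H_z|$, one of these quads contains no line of $H_z$. By convexity it meets $H$ only in $z$. So $\Omega$ contains at least $k_i^H/2$ distinct quads. A point lies in at most $m^2$ quads, and hence
$$\frac{k_i}{2m^i}\cdot\frac{t^2}{2m}\le m^2|\Omega|.\tag{4}$$

The ratio $k_{j+1}/k_j=b_j/c_{j+1}$ lies between $1$ and $mt$ for $j<e$. For $e\le j<D$ it is at most $mt/c_{e+1}\le2m^3$. In both cases, therefore,
$$|\Omega|\le(D+1)(2m^3)^D\,mt\,k_i.$$
With (4) this gives $t\le m^{O(D)}$, contradicting (2). The claim is proved.

By Lemma 8 and induction, $\tau_i=[i]$ for all $i<e$. The last step gives $m\le[e]\le\tau_e$. Hence $\tau_e=m=[e]$ and $e=D$. ∎

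*Proof of Proposition 4.* We show that $\phi_i=1+(\phi_1-1)[i]$ for $2\le i<D$. Choose an $i$-flat inside an $(i+1)$-flat at a point $x$, and let $H\subset X$ be the corresponding spaces. If $i+1=D$, then $X$ is the whole graph.

Let $w\in X\setminus H$ have a neighbour $z\in H$, and put $L=zw$. By the remark after Lemma 7, the $[i]$ quads $Q(L,M)$ with $M\in H_z$ are distinct and lie in $X$. Moreover, $M$ is the only line of $H_z$ in $Q(L,M)$, so $Q(L,M)\cap H=M$.

These quads contain $1+q[i]=[i+1]$ lines through $w$, which are all the lines of $X_w$. It follows that $w$ has exactly
$$\gamma=1+(\phi_1-1)[i]$$
neighbours in $H$. It also follows that every neighbour of $w$ in $X$ is within distance 1 of $H$. As $X$ is connected, every point of $X\setminus H$ has $\gamma$ neighbours in $H$.

Consider the points of $X$ at distances $i$ and $i+1$ from $x$. Each point of the first kind has the same number of neighbours of the second kind. Each point of the second kind has $c_{i+1}$ neighbours of the first kind, and $\gamma$ of these lie in $H$. So, by (3),
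$$\frac{\gamma}{c_{i+1}}=\frac{k_i^H}{k_i^X}=\prod_{l<i}\frac{[i]-[l]}{[i+1]-[l]}=\frac1{[i+1]}.$$
Since $c_{i+1}=[i+1]\phi_i$, we get $\phi_i=\gamma$.

Thus $\Gamma$ has the parameters in (R3), with $a=\phi_1-1\le q$, $\beta=t-1$ and $[D]=m$. By (2), the result (R3) applies. ∎

## 4. Concentration of the spectrum

In Sections 4 and 5 we assume, in addition to (2), that

$$r\ge2,\qquad\text{or}\qquad r=1\ \text{ and }\ \phi_2>t/(2m^2).$$

Let $N$ be the point–line incidence matrix, so that $NN^{\mathsf T}=A+mI$. There are $v=nm/t$ lines. The matrix $B=N^{\mathsf T}N-tI$ is the adjacency matrix of the intersection graph of the lines. That graph is connected and has valency $t(m-1)$.

### 4.1 A tridiagonal matrix

The *spectral measure* of an irreducible symmetric tridiagonal matrix assigns to each eigenvalue the squared first coordinate of a unit eigenvector. This mass is always positive.

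**Lemma 11.** *Let $T$ be the symmetric tridiagonal matrix indexed by $1,\dots,D-1$ with*
$$T_{jj}=\tau_j(t-\phi_j)+(m-\tau_j)\phi_{j-1},\qquad T_{j,j+1}=\sqrt{\tau_j\phi_j(m-\tau_{j+1})(t-\phi_j)}.$$
*Its eigenvalues are the numbers $\theta+m$, where $\theta\ne k,-m$ is an eigenvalue of $\Gamma$. Its spectral measure at $\theta+m$ is proportional to $(k-\theta)(\theta+m)\operatorname{mult}(\theta)$.*

*Proof.* Let $R$ be a $p\times(p+1)$ upper bidiagonal matrix with nonzero bidiagonal entries. It maps the first basis vector to a multiple of the first basis vector, and $R^{\mathsf T}(RR^{\mathsf T})^jR=(R^{\mathsf T}R)^{j+1}$. So the spectral measure of $RR^{\mathsf T}$ at $\lambda$ is proportional to $\lambda$ times that of $R^{\mathsf T}R$.

We apply this twice. Let row $j$ of $R_1$, for $0\le j<D$, have the entries
$$\sqrt{(m-\tau_j)\phi_j},\qquad \sqrt{\tau_{j+1}(t-\phi_j)}.$$
Let row $j$ of $R_2$, for $1\le j<D$, have the entries
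$$\sqrt{(m-\tau_j)(t-\phi_{j-1})},\qquad -\sqrt{\tau_j\phi_j}.$$
Then $R_1^{\mathsf T}R_1$ has diagonal entries $a_i+m$ and off-diagonal entries $\sqrt{b_ic_{i+1}}$. Its spectral measure at $\theta+m$ is therefore $\operatorname{mult}(\theta)/n$. Direct multiplication gives
$$R_2^{\mathsf T}R_2=mtI-R_1R_1^{\mathsf T},\qquad R_2R_2^{\mathsf T}=mtI-T.$$
Since $mt-(\theta+m)=k-\theta$, the lemma follows. ∎

### 4.2 Chains and forks

A *$j$-chain* is a sequence of lines $\ell_0,\dots,\ell_j$ in which consecutive lines are distinct and meet, and consecutive intersection points $x_i=\ell_{i-1}\cap\ell_i$ are distinct.

Let $1\le j\le r$. Since $\tau_i=\phi_{i-1}=1$ for $1\le i\le r$, induction on $j$ gives
$$\partial(x_1,\ell_j)=j-1,\qquad \partial(x,\ell_j)=j\quad\text{for }x\in\ell_0\setminus\{x_1\}.\tag{5}$$
Hence the two end lines determine $j$, $x_1$ and $x_j$. The geodesic from $x_1$ to $x_j$ is unique, because $c_i=1$ for $i\le r$. So two lines are joined by at most one chain of length at most $r$.

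Let $\Pi$ be the orthogonal projection onto an eigenspace of $N^{\mathsf T}N$. *For the ends of a $j$-chain with $0\le j\le r$, the entry $\Pi(\ell_0,\ell_j)$ is a number $\pi_j$ depending only on $j$.* For a nonzero eigenvalue this follows from (5), since $\Pi$ is a multiple of $N^{\mathsf T}EN$ for a primitive idempotent $E$ of $\Gamma$. For the eigenvalue zero, subtract the other projections from $I$.

Suppose now that $r\ge2$, and put $h=\lfloor r/2\rfloor\ge r/3$. Fix a line $\ell_0$. A *stem* is an $(h-1)$-chain $\ell_0,\dots,\ell_{h-1}$ together with a point $x_h\in\ell_{h-1}$, where $x_h\ne x_{h-1}$ if $h>1$. A *fork* on this stem is a pair $L,L'$ of distinct lines through $x_h$, both different from $\ell_{h-1}$. Forks exist because $m\ge3$.

Take forks on two different stems. Go back along the first stem to where the stems part, and then out along the second. This joins each line of the first fork to each line of the second by a chain. The four chains have the same length, which is at most $2h\le r$. Writing $\mathbf e_L$ for the standard basis vectors, we conclude:

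$(**)$ The vectors $\Pi(\mathbf e_L-\mathbf e_{L'})$ belonging to forks on different stems are orthogonal.

The next lemma is a variant of Terwilliger's tree bound [19].

**Lemma 12.** *Every eigenvalue $\lambda\ne0,mt$ of $N^{\mathsf T}N$ has multiplicity at least $t-1$. If $r\ge2$, every eigenvalue $\lambda\ne mt$, including $0$ if it occurs, has multiplicity at least $(t-1)^h$.*

*Proof.* For $\theta=\lambda-m$, the vectors $\hat x$ of the points on a line have Gram matrix $(1-u_1)I+u_1J$. This has rank at least $t-1$.

For the second claim, the identity $B\Pi=(\lambda-t)\Pi$ gives $t(m-1)\pi_1=(\lambda-t)\pi_0$. So $\pi_1<\pi_0$, and the vectors in $(**)$ are nonzero. There are at least $(t-1)^h$ stems. ∎

### 4.3 The number of points

**Lemma 13.** *If $r\ge2$ and $D\ge r+2$, then every eigenvalue of $T$ is less than $5t/4$.*

*Proof.* Suppose that $T$ has an eigenvalue $\lambda=\theta+m\ge5t/4$. Use the vectors $\hat x$ for $\theta$, and put $\hat L=\sum_{x\in L}\hat x$. If $\partial(x,L)=j$, then
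$$\langle\hat x,\hat L\rangle=U_j:=\phi_ju_j+(t-\phi_j)u_{j+1}.$$
From $\sum_{L\ni x}\hat L=\lambda\hat x$ we get $\lambda u_j=\tau_jU_{j-1}+(m-\tau_j)U_j$.

Put $g_j=u_j-u_{j+1}$, and put $\delta_j=U_{j-1}-U_j$ with $\delta_0=0$. Then
$$\delta_j=\phi_{j-1}g_{j-1}+(t-\phi_j)g_j,\qquad \lambda g_j=\tau_j\delta_j+(m-\tau_{j+1})\delta_{j+1}.$$
The second identity at $j=0$ gives $0<g_0\le m\delta_1/t$. Eliminating the $g_j$ gives, for $1\le j\le r$,
$$(t-\phi_j)(m-\tau_{j+1})\,\delta_{j+1}=(\lambda-T_{jj})\,\delta_j-\delta_{j-1}.$$
The coefficient on the left lies in $(0,mt]$, and $\lambda-T_{jj}\ge t/4-m$. By induction, $\delta_{j+1}\ge\delta_j/(8m)>0$. Hence
$$\delta_{r+1}\ge(8m)^{-r}\delta_1.$$

Choose $w$ and $\ell_0$ with $\partial(w,\ell_0)=r$, and let $x_0\in\ell_0$ be a near point. Consider the stems whose lines are all at distance $r$ from $w$ and whose points $x_1,\dots,x_h$ are all at distance $r+1$ from $w$. At each stage there are at least $t-\alpha-1\ge t/2$ choices for the next point and $\tau-1\ge1$ choices for the next line. So there are at least $(t/2)^h$ such stems.

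Since $2\le\tau<m$, each of these stems has a fork with $\partial(w,L)=r$ and $\partial(w,L')=r+1$. By (5), both $L$ and $L'$ are at distance $h$ from $x_0$. Therefore
$$\langle\hat w-\hat x_0,\ \hat L-\hat L'\rangle=\delta_{r+1},\qquad \|\hat L-\hat L'\|^2=2(t-1)\delta_1.$$
The vectors $\hat L-\hat L'$ are pairwise orthogonal by $(**)$. The triangle inequality along a geodesic gives $\|\hat w-\hat x_0\|^2\le2r^2g_0\le2r^2m\delta_1/t$. Bessel's inequality now yields
$$(t/2)^h\le4mr^2(8m)^{2r}.$$
As $h\ge r/3$, this contradicts (2). ∎

**Lemma 14.** *We have $n\le K(mt)^{r+1}$, where $K=m^{O(D)}$ if $r=1$ and $K=O(m)$ if $r\ge2$.*

*Proof.* We always have $k_j\le(mt)^j$, which settles the case $D=r+1$. If $r=1$, then $k_{j+1}/k_j\le mt/\phi_2\le2m^3$ for $j\ge2$, which settles that case.

Let $r\ge2$ and $D\ge r+2$. By Lemma 13, $T_{jj}<5t/4$ for all $j$. Taking $j=r+1$ gives
$$c_{r+2}\ge\tau\phi_{r+1}>\tau t-5t/4\ge3t/4.$$
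So $k_{r+2}\le2mk_{r+1}$. The product of the two summands of $T_{jj}$ is $b_jc_j$, so $b_jc_j\le(5t/8)^2$. For $j\ge r+2$ it follows that
$$k_{j+1}/k_j\le b_jc_j/c_{r+2}^2\le25/36.$$
Summing the geometric series proves the lemma. ∎

### 4.4 The concentration result

**Proposition 15.** *We have $\|T-tI\|<\eta t$, $D\le r+2$ and $\ker N=0$. If $D=r+2$, then $\phi=\phi_{r+1}$ satisfies*
$$|\tau(t-\phi)-t|\le2\eta t.\tag{6}$$

*Proof. Step 1: the eigenvalues.* The number of $j$-chains between two lines is the corresponding entry of $P_j(B)$, where $P_0=1$, $P_1=\zeta$ and
$$P_{j+1}(\zeta)=(\zeta-m+2)P_j(\zeta)-\beta_jP_{j-1}(\zeta).$$
Here $\beta_1=t(m-1)$, and $\beta_j=(t-1)(m-1)$ for $j\ge2$. The matrix $P_r(B)$ has entries 0 and 1, and row sums at most $(mt)^r$. So $\operatorname{tr}P_r(B)^2\le v(mt)^r$.

If $|\zeta|\ge\eta t$, induction gives $|P_{j+1}(\zeta)|\ge(\eta t/2)|P_j(\zeta)|$. By Lemma 14, the eigenvalues $\zeta$ of $B$ with $|\zeta|\ge\eta t$ therefore have total multiplicity at most
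$$v(mt)^r(\eta t/2)^{-2r}\le Km^2(2m/\eta)^{2r}.$$
By (2), this is less than $t-1$ if $r=1$, and less than $(t-1)^h$ if $r\ge2$. Lemmas 11 and 12 now give $\|T-tI\|<\eta t$. They also give $\ker N=0$ when $r\ge2$.

*Step 2: the diameter.* Let $D\ge r+2$. The entry $T_{r+1,r+1}=\tau(t-\phi)+(m-\tau)\alpha$ is within $\eta t$ of $t$. This gives (6), and hence $\phi\ge t/3$. If $D\ge r+3$, then
$$T_{r+1,r+2}^2\ge\phi\,\tau(t-\phi)\ge t^2/6,$$
contradicting Step 1. So $D\le r+2$.

*Step 3: the kernel when $r=1$.* Now $D=3$. Put $d=\dim\ker N$, and let $\Pi$ be the projection onto $\ker N$. By Step 1 we have an orthogonal spectral decomposition
$$B=\frac{t(m-1)}{v}J-t\Pi+R,\qquad\|R\|<\eta t.\tag{7}$$

Write $\approx$ for equality up to an error $m^{O(1)}\eta$, where the exponent does not depend on $C_1$ or $C_2$. We have $k_2/t^2\approx m(m-1)/(\tau\alpha)$. By (6), $k_3/k_2\approx(m-\tau)/(m(\tau-1))$. Hence
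$$\frac vt\approx\frac{m(m-1)^2}{\alpha(\tau-1)}.$$

Two concurrent lines are both met by exactly $m-2+(t-1)(\alpha-1)$ other lines. So
$$\operatorname{tr}B^3/t^3\approx(v/t)(m-1)(\alpha-1).$$
On the other hand, $|\operatorname{tr}R^3|\le\eta t\operatorname{tr}B^2=\eta t^2v(m-1)$, so (7) gives $\operatorname{tr}B^3/t^3\approx(m-1)^3-d$. Comparing the two expressions gives
$$d=(m-1)^3\left(1-\frac{m(\alpha-1)}{\alpha(\tau-1)}\right).\tag{8}$$
The equality is exact: $d$ is an integer, the right side has denominator less than $m^2$, and the error is less than $m^{-2}$ when $C_1$ is large. In particular, $d\le m^3$.

Suppose that $d>0$, and put $G=(v/d)\Pi$. This matrix is positive semidefinite, with rank $d$ and unit diagonal. Since $N\Pi=0$, its entry at two concurrent lines is $-1/(m-1)$. Define the polynomials
$$p(x)=(m-1-dx)\bigl(1+(m-1)x\bigr),\qquad g(x)=\bigl(1+(m-1)x\bigr)p(x),$$
and write $p[G]$ and $g[G]$ for their entrywise applications to $G$.

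The matrix $g[G]$ vanishes wherever $B$ is nonzero. So (7) gives
$$0=\operatorname{tr}\bigl(B\,g[G]\bigr)=\frac tv\operatorname{tr}\bigl(p[G]^2\bigr)+\operatorname{tr}\bigl(R\,g[G]\bigr).$$
Every entrywise power of $G$ is positive semidefinite with trace $v$. Hence the last term is at most $m^{O(1)}\eta tv$ in absolute value.

The matrix $p[G]$ has trace $v\,p(1)$ and rank at most $1+d+d^2$. By the Cauchy–Schwarz inequality,
$$p(1)^2\le(1+d+d^2)\,v^{-2}\operatorname{tr}\bigl(p[G]^2\bigr)\le m^{O(1)}\eta<1.$$
Since $p(1)=m(m-1-d)$ is an integer, $d=m-1$. Equation (8) becomes
$$(m-2)\,\alpha(\tau-1)=(m-1)^2(\alpha-1).$$
As $m-2$ and $m-1$ are coprime, $(m-1)^2$ divides $\alpha(\tau-1)$. But $\alpha\le\tau\le m-1$, so $0<\alpha(\tau-1)<(m-1)^2$. This contradiction shows that $d=0$. ∎

## 5. The arithmetic of the remaining cases

Since $\ker N=0$, the eigenvalue $-m$ has multiplicity $n-v=n(t-m)/t$. Let $(u_j)$ be its standard sequence, and put $w_j=k_ju_j^2$. Then $\sum_jw_j=t/(t-m)$. By (1),
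$$\frac{w_{j+1}}{w_j}=\frac{(m-\tau_j)\phi_j}{\tau_{j+1}(t-\phi_j)}.$$
Thus $w_0=1$, and $w_j=\frac m{t-1}\left(\frac{m-1}{t-1}\right)^{j-1}$ for $1\le j\le r$. If this formula were continued for all $j\ge 1$, the total would also be $t/(t-m)$. Therefore
$$\sum_{j>r}w_j=w_r\,\frac{m-1}{t-m}.\tag{9}$$

**Proposition 16.** *If $D=r+1$, then $\Gamma$ is as in (c).*

*Proof.* Here $r\ge2$ and $\tau=m$. Equation (9) reads $\alpha(t-m)=m(t-\alpha)$, so $\alpha=m$.

Let $\ell\ne L$ be lines, and let $x\in\ell$. If $\partial(x,L)=r$, then Lemma 3 shows that every line through $x$ contains a point at distance $r-1$ from $L$. So in all cases $\ell$ has a point within distance $r-1$ of $L$. Hence any two lines are joined by a chain of length at most $r$, and this chain is unique. The dual geometry is thus a Moore geometry of diameter $r$. By (R5), $r=2$.

The intersection graph of the lines is now strongly regular, with valency $k'=t(m-1)$, $\lambda=m-2$ and $\mu=1$. We apply the usual multiplicity condition (compare [3, §1.3]). Let $\Delta$ be the difference of its two nontrivial eigenvalues, so that
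$$\Delta^2=(m-3)^2+4(k'-1).$$
Since $v-1=k'(k'-m+2)$ and $\operatorname{tr}B=0$, the positive integer
$$Z=k'\bigl(2+(m-3)(k'-m+2)\bigr)$$
equals $\Delta$ times the difference of the two multiplicities. So $\Delta$ is an integer dividing $Z$.

Modulo $\Delta$ we have $4k'\equiv(m-1)(5-m)$. Hence
$$0\equiv16Z\equiv(m-1)^2(m-5)(m^2-4m-1)\pmod\Delta.$$
As $\Delta\ge\sqrt t$, assumption (2) forces the right side to be zero. So $m=5$. Then $\Delta^2=16t$, so $t$ is a square. With $s=t-1$, the intersection array is the one in (c). ∎

**Proposition 17.** *If $D=r+2$, then $t\le m^{O(r)}$ and $r=O(m)$.*

*Proof.* Equation (9) now reads
$$\frac{\alpha}{\tau(t-\alpha)}\left(1+\frac{(m-\tau)\phi}{m(t-\phi)}\right)=\frac1{t-m}.$$
This simplifies to
$$\tau(t-\phi)(m-\alpha)=\alpha(m-\tau)(t-m),$$
where $\alpha\le\tau<m$. By (6), the fraction $\alpha(m-\tau)/(m-\alpha)$ differs from 1 by less than $1/m$, so it equals 1. Hence
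$$\alpha(m-\tau)=m-\alpha,\qquad \tau(t-\phi)=t-m,\qquad 2\le\alpha\le m/2.\tag{10}$$

*The bound on $t$.* We have
$$k_{r+1}=\frac{m(m-1)^r(t-1)^r(t-\alpha)}{\tau\alpha},\qquad m\phi\,k_{r+2}=(m-\tau)(t-\phi)\,k_{r+1}.$$
So $\phi$ divides $(m-\tau)t\,k_{r+1}$. Therefore $P=\tau\phi=(\tau-1)t+m$ divides
$$m(m-1)^r(m-\tau)\,t(t-1)^r(t-\alpha).$$
Multiply by $(\tau-1)^{r+2}$ and use $(\tau-1)t\equiv-m\pmod P$. We find that $P$ divides the positive integer
$$m^2(m-1)^r(m-\tau)(m+\tau-1)^r\bigl(m+\alpha(\tau-1)\bigr).$$
Thus $t\le P\le m^{O(r)}$.

*The bound on $r$.* We adapt an idea that Bannai and Ito [2] used for Moore graphs: the sum of two extreme eigenvalues must be an integer. We may assume that $r$ exceeds a large absolute constant. Below, $o(1)$ refers to $r\to\infty$ and is uniform in the other parameters.

Put $\rho=\sqrt{(m-1)(t-1)}$. By (10),
$$T=(t+m-2)I+\rho\,(T_0-Y),\qquad Y=\operatorname{diag}(0,\dots,0,y_1,y_2),$$
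where $y_1=(\alpha-1)/\rho$ and $y_2=(m+\alpha-2)/\rho$ are positive and, by (2), very small. The tridiagonal matrix $T_0$ has order $r+1$ and zero diagonal. Its off-diagonal entries are $1,\dots,1,\kappa$, where
$$\kappa^2=(m-\alpha)(t-\alpha)/\rho^2\in[0.49,\,1].$$

For $0<\psi<\pi$, define a vector $\xi$ by
$$\xi_j=\sin j\psi\quad(1\le j\le r),\qquad \kappa\,\xi_{r+1}=\sin(r+1)\psi+y_1\sin r\psi.$$
It satisfies the first $r$ equations of the system $(T_0-Y)\xi=2\cos\psi\cdot\xi$. The last equation is equivalent to $\operatorname{Im}\bigl(e^{\mathrm i(r+2)\psi}\chi(e^{-\mathrm i\psi})\bigr)=0$, where
$$\chi(z)=1+(y_1+y_2)z+(1-\kappa^2+y_1y_2)z^2+y_1z^3.$$

On the unit circle, $|\chi-1|\le0.6$. So the function
$$\Theta(\psi)=(r+2)\psi+\arg\chi(e^{-\mathrm i\psi})$$
increases from $0$ to $(r+2)\pi$ on $[0,\pi]$, with derivative $r+O(1)$. The eigenvalues of $T_0-Y$ are therefore $2\cos\psi_j$ for $1\le j\le r+1$, where $\Theta(\psi_j)=j\pi$. The spectral measure at the $j$th eigenvalue is $\sin^2\psi_j/\|\xi\|^2$. There are two cases.

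* For $j\in\{1,r+1\}$, we have $\sin\psi_j=(1+o(1))\pi/r$ and $\|\xi\|^2=(\frac12+o(1))r$. The mass is $(2+o(1))\pi^2/r^3$.
* For $2\le j\le r$, we have $\sin\psi_j\ge(2-o(1))\pi/r$ and $\|\xi\|^2\le r+O(1)$. The mass is at least $(4-o(1))\pi^2/r^3$.

By Proposition 15, $(k-\theta)(\theta+m)=(1+O(\eta))(m-1)t^2$ for all eigenvalues $\theta\ne k,-m$ of $\Gamma$. Let $\theta_+$ and $\theta_-$ be the largest and smallest of these. By Lemma 11, both have strictly smaller multiplicity than every eigenvalue between them.

Algebraically conjugate eigenvalues have equal multiplicities, and $k$ and $-m$ are rational. So $\{\theta_+,\theta_-\}$ is closed under conjugation, and $\theta_++\theta_-$ is an integer.

Conjugation by $\operatorname{diag}((-1)^j)$ turns $T_0-Y$ into $-(T_0+Y)$. Hence
$$\sigma:=2(t-2)-\theta_+-\theta_-=\rho\bigl(\lambda_{\max}(T_0+Y)-\lambda_{\max}(T_0-Y)\bigr).$$
This integer is positive, by the Perron–Frobenius theorem.

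Let $\omega$ be a unit eigenvector of $T_0+Y$ for its largest eigenvalue. Up to the signs of its coordinates, $\omega$ is the normalized vector $\xi$ belonging to $\psi_{r+1}$. So its last two coordinates are $O(r^{-1/2})$. Using $\omega$ as a test vector for $T_0-Y$ gives
$$1\le\sigma\le2\rho\,\omega^{\mathsf T}Y\omega=O(m/r).$$
Thus $r=O(m)$. ∎

## 6. Proofs of the main results

*Proof of Theorem 1.* Suppose first that $\Gamma$ is not geometric. Then (R1) gives $k\le m^{O(D)}$. If $c_2\ge2$, it leaves only finitely many graphs for each $m$. If $c_2=1$, it gives $k<m(m^2+m)$. So (d) holds.

Now let $\Gamma$ be geometric. The claimed bounds increase with $m$, so we may assume that the smallest eigenvalue is exactly $-m$. If $m=2$, then $\Gamma$ is a line graph, and (R4) gives (b) or $k\le112$.

Let $m\ge3$. If $r=1$, then $D<2m$ by (R2). So if (2) fails, then $t\le m^{O(\min(D,m))}$.

If (2) holds, then Proposition 4 or Proposition 15 applies. The first gives (a). The second gives $D\in\{r+1,r+2\}$, and Propositions 16 and 17 then give either (c) or $t\le m^{O(\min(D,m))}$. Since $k<mt$, the theorem follows. ∎

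*Proof of Corollary 2.*

1. The graphs in (b) and (c) have $c_2=1$. In case (d) we have $k\le m^{Cm}$, and $D<2m$ by (R2). So $n\le m^{O(m^2)}$.
2. This follows from Theorem 1 and (R6).
3. This follows from part 2, since $D\le m$ in case (a) and $D\le6$ in cases (b) and (c).
4. A graph of order $(s,2)$ has smallest eigenvalue at least $-3$. If $c_2=1$, it belongs to none of (a)–(c), and to none of the infinite families in the Sims–Neumaier theorem. Apply part 2 when $D\ge3$, and [16] when $D=2$. ∎

**Remaining questions.** For fixed $D$, the bound in (d) is polynomial in $m$. For $D=3$ the exponent must be at least 4, because generalized hexagons of order $(q^3,q)$ have $m=q+1$ and $k=q^3(q+1)$. I do not know whether the exponent can be chosen independently of $D$. Case (c) can be absorbed into (d) if there are only finitely many strongly regular graphs with $\lambda=3$ and $\mu=1$.
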